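# TAP solutions are the metastable states of spherical spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the metastable states of spherical mixed $p$-spin models at every temperature, with a linear external field or a non-linear spike. A metastable state is defined intrinsically, as a piece of the Gibbs measure that lies behind an exponential bottleneck and satisfies a dimension-free logarithmic Sobolev inequality. We prove that these states are in bijection with the non-degenerate local maxima of the Thouless–Anderson–Palmer (TAP) energy that satisfy an explicit strengthening of Plefka's condition. The free energy of every state equals the TAP energy at its barycenter, to leading order. For the pure $p$-spin model the Gibbs measure is a mixture of these states at every temperature below the dynamical one.

## 1. Introduction

This article determines the metastable states of spherical spin glasses. The TAP approach rests on two postulates: the states of a spin glass are labelled by certain local maxima of the TAP energy, and the value at such a maximum is the free energy of its state. We define states without reference to the TAP energy, prove both postulates for all states at once, and find exactly which local maxima count.

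We use the notation of [Bel22]. Let $\langle a,b\rangle=\frac1N a\cdot b$, with norm $\|\cdot\|$, distance $d$, unit ball $B_N$ and unit sphere $S_{N-1}$. Let $E$ be the uniform distribution on $S_{N-1}$. Fix $\beta>0$ and a non-zero polynomial $\xi(x)=\sum_{p\ge2}a_px^p$ with $a_p\ge0$. Let $H_N$ be the centered Gaussian polynomial on $\mathbb R^N$ with covariance $N\xi(\langle\sigma,\sigma'\rangle)$.

The external field is a smooth function $f_N$ that depends only on the projection onto a subspace of dimension $o(N)$. We assume that $f_N/N$ and each of its derivatives is bounded on every ball, with respect to $\|\cdot\|$ and uniformly in $N$. Linear fields and polynomial spikes are examples. Put $H_N^f=H_N+f_N$ and $Z_N(A)=E[1_A\exp(\beta H_N^f)]$, and let $\mathcal G=Z_N(\cdot)/Z_N(S_{N-1})$ be the Gibbs measure.

**Definition 1.1** (Metastable state). Let $\nu$ be a probability measure on $S_{N-1}$ with a smooth positive density, and let $A\subset S_{N-1}$ be open. The pair $(\nu,A)$ is a *$c$-state* if

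- (S1) $\nu(\cdot\,|A)=\mathcal G(\cdot\,|A)$;
- (S2) $\nu\big(d(\sigma,S_{N-1}\setminus A)\le c\big)\le e^{-cN}$;
- (S3) $c\operatorname{Ent}_\nu(\varphi^2)\le\int|\nabla\varphi|^2d\nu$ for all smooth $\varphi$, where $|\cdot|$ is the Euclidean norm.

Thus $\nu$ is a piece of the Gibbs measure that is surrounded by an exponential bottleneck and has no slow modes of its own.

With $\mathrm{On}(q)=\xi(1)-(1-q)\xi'(q)-\xi(q)=\int_q^1(1-r)\xi''(r)dr$, the TAP energy is
$$H_{\rm TAP}(m)=\beta H_N^f(m)+\frac N2\log(1-\|m\|^2)+N\frac{\beta^2}{2}\mathrm{On}(\|m\|^2).$$
Define the continuous function
$$\Lambda(q)=\beta^2\sup_{q<r<1}(1-q)(1-r)\frac{\xi'(r)-\xi'(q)}{r-q}.\tag{1.1}$$

**Definition 1.2** (Stable solution). A point $m$ with $\|m\|<1$ is a *$\delta$-stable solution* if
$$\nabla H_{\rm TAP}(m)=0,\qquad \nabla^2H_{\rm TAP}(m)\le-\delta I,\qquad\Lambda(\|m\|^2)\le1-\delta .$$

In the theorems below $N$ is large, and constants may depend on $\beta$, $\xi$ and $(f_N)$.

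**Theorem 1.3** (Stable solutions are states). *For every $\delta>0$ there are $c>0$ and $\varepsilon_N\to0$ such that the following holds with probability at least $1-e^{-N}$. To every $\delta$-stable solution $m$ there corresponds a $c$-state $(\nu_m,A_m)$. The sets $A_m$ are disjoint, and*
$$\Big\|\int\sigma\,d\nu_m-m\Big\|\le\varepsilon_N,\qquad\big|\log Z_N(A_m)-H_{\rm TAP}(m)\big|\le\varepsilon_NN.\tag{1.2}$$

**Theorem 1.4** (There are no other states). *For every $c>0$ there are $\delta,c'>0$ such that the following holds with probability at least $1-e^{-N}$. For every $c$-state $(\nu,A)$ there is exactly one $\delta$-stable solution $m$ with $\|\nu-\nu_m\|_{\rm TV}\le e^{-c'N}$.*

There can be exponentially many states, and nothing is assumed about their Gibbs weights. Langevin dynamics with a warm start in a state equilibrates there in time $O(\log N)$ and stays for an exponentially long time (Remark 6.2).

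Belius [Bel22] bounds the free energy above by $\sup H_{\rm TAP}$. He asks for matching bounds at all temperatures, and notes that some $m$ must then be excluded. Theorems 1.3 and 1.4 answer this question state by state. Letting $r\downarrow q$ in (1.1) shows that $\Lambda(q)<1$ implies Plefka's condition $\beta^2(1-q)^2\xi''(q)<1$. Plefka's condition alone is not enough. For $\xi(x)=x^p$ with $p\ge3$ and $f_N=0$, the origin is always a non-degenerate local maximum satisfying it, but $\Lambda(0)=\beta^2/\beta_d^2$, where
$$\beta_d^2=\frac{(p-1)^{p-1}}{p(p-2)^{p-2}}$$
is the dynamical threshold of [CHS93]. Beyond this threshold the Gibbs measure is carried by non-zero solutions.

**Theorem 1.5** (Gibbs measure of the pure model). *Let $\xi(x)=x^p$ with $p\ge3$, let $f_N=0$, and let $\beta>\beta_d$. There are $\delta,c>0$ such that with probability at least $1-e^{-cN}$,*
$$\Big\|\mathcal G-\sum_m\mathcal G(A_m)\,\nu_m\Big\|_{\rm TV}\le e^{-cN},$$
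*where the sum is over the $\delta$-stable solutions.*

The weights are given by (1.2). We do not treat Ising spins. Marginal solutions, which are expected under full replica symmetry breaking, carry no state in our sense by Theorem 1.4, and we say nothing further about them.

### 1.1. Related work and historical remarks

The TAP energy comes from [TAP77] and its stability condition from [Ple82]. In physics, the identification of TAP solutions with states of the spherical model was developed in [KPV93, CS95, BBM96]. Biroli and Kurchan [BiK01] argued that states defined through the dynamics are the TAP solutions.

Variational TAP formulas for the total free energy were proved in [BK19, Sub24, CPS23, BBF26], and the maximal TAP energy was studied in [BS22]. The formulas of [Sub24, CPS23] hold uniformly in $m$, but for a free energy of many constrained replicas. In (1.2) there is a single copy of the system, and the sets are disjoint.

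The Gibbs measure was decomposed into bands around critical points at sufficiently low temperature in [Sub17, BSZ20]. Metastable bands and shattering were established for pure models in certain temperature ranges in [BJ21, EMS23]. Dynamics started in a band were studied on bounded time scales in [DS25]. Functional inequalities and sampling guarantees at high temperature appear in [GJ19, HMP24, HMRW24]. These works do not classify the metastable states, nor prove mixing inside each of them.

Our proof borrows several ideas. The iteration of Section 4 is Bolthausen's [Bol14], started from a spin configuration as in reconstruction on trees [MM06]. Building approximate transport maps from Schwinger–Dyson equations comes from random matrix theory [GS14, BFG15]. Uniform control of Hessian spectra is used in [Sub21a], and free probability is applied to TAP Hessians in [DLSS26]. Our balanced measures are a weak form of the locally stationary distributions of [LMRRW24]. Section 8 uses the recentering and the annealed bound of [Bel22].

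### 1.2. Overview of article

Section 2 sketches the proof and Section 3 sets up the calculus we use. Sections 4 and 5 contain the main identities. Theorems 1.3, 1.4 and 1.5 are proved in Sections 6, 7 and 8. The appendix proves the one probabilistic input to Theorems 1.3 and 1.4. Unspecified constants $c,C>0$ may change from line to line.

## 2. Sketch of proof

Fix a stable solution $m$. We switch on the disorder along a path of Hamiltonians $H_s$, $0\le s\le1$, for each of which $m$ is stable. We seek a flow on the sphere that carries the state at $s=0$ along this path. Its velocity field is $-v$, where $v$ should solve
$$\operatorname{div}v+v\cdot\nabla H_s=\partial_sH_s-\text{const}.\tag{2.1}$$

It is enough to solve (2.1) up to an error $o(N)$, provided that all derivatives obey dimension-free bounds. A small function with bounded third derivative has a small Hessian. So the state, pulled back by the flow, satisfies the Bakry–Émery criterion.

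Functions of the form $(\operatorname{div}v+v\cdot\nabla H_s)/N+o(1)$ form an ideal, because multiplying $v$ by a smooth scalar adds only a rank one term to its Jacobian. Solving (2.1) is therefore a computation modulo this ideal. We run the TAP iteration from the configuration $x$ itself. Modulo the ideal, the iterates $x=m^0,m^1,m^2,\dots$ have the overlaps of a reverse martingale, and the energy lost along the way is the Onsager term. The condition $\Lambda<1$ makes $\|m^k\|^2$ descend all the way to $\|m\|^2$. After boundedly many steps we jump to $m$ using the inverse TAP Hessian. The constant in (2.1) turns out to be the $s$-derivative of the TAP energy, which gives (1.2).

For the converse we apply the same iteration to a sample from an arbitrary state. Property (S3) forces the limit to be a stable solution. Running the flow backwards then identifies the state.

## 3. The Hessians and a calculus of tame functions

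Write $\tau=\frac1N\operatorname{Tr}$. The following is proved in the appendix.

**Lemma 3.1.** *There are $L<\infty$ and events $\mathcal R_N$, of probability at least $1-e^{-N}$ for large $N$, on which $\sup_{B_N}|H_N|\le LN$ and*
$$\tau\big(\nabla^2H_N(a_1)\cdots\nabla^2H_N(a_n)\big)=\sum_{\mathsf p}\prod_{\{i,j\}\in\mathsf p}\xi''(\langle a_i,a_j\rangle)+o(1).\tag{3.1}$$
*The sum is over non-crossing pairings of $\{1,\dots,n\}$. For fixed $n$ and $R$, the error is uniform over $\mathcal R_N$ and over $\|a_i\|\le R$.*

In particular the spectral distribution of $\nabla^2H_N(a)$ is asymptotically semicircular with edges $\pm2\sqrt{\xi''(\|a\|^2)}$, uniformly on balls.

Until Section 8 the argument is deterministic. Every object may depend on $N$, on a realization in $\mathcal R_N$, and on further data such as a solution or a state. "Bounded" and "$o(1)$" are always uniform in all of these.

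A scalar, vector or matrix valued map on an open subset of $\mathbb R^N$ is *tame* if it and each of its derivatives is bounded. Here vectors carry the norm $\|\cdot\|$ and matrices the operator norm. A parameter $s\in[0,1]$, when present, counts as one of the variables, and $D$ denotes the derivative in $x$. A map on the sphere is tame if its radial extension to the shell $\{\frac12<\|x\|<2\}$ is tame. Sets called $\Omega$ are open subsets of this shell.

Tameness is preserved by sums, products, compositions, derivatives and $\tau$. It is preserved by inversion if the inverse is bounded. By Grönwall's inequality, tame tangent vector fields have tame flows. Since $H_N$ has bounded degree, Lemma 3.1 and polarization show that $H_N/N$ is tame on every ball. Taylor's formula along great circles gives the next lemma.

**Lemma 3.2.** *Suppose that a tame function is $o(1)$ on a spherical cap of fixed radius. Then its first and second derivatives along the sphere are $o(1)$ at the center of the cap.*

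A *field* is a function $h$ such that $h/N$ is tame on every ball and $h$ depends only on a projection of rank $o(N)$. In Sections 3–5 we let
$$H=s\beta H_N+h,\qquad\zeta=s^2\beta^2\xi,$$
where $h$ is a field and $s\in[0,1]$.

### 3.1. Wick products

Let $\mathcal W$ consist of the matrix valued maps $\sum_i\phi_i\nabla^2H_N(y_i)+R$. Here the sum has boundedly many terms, $\phi_i$, $y_i$ and $R$ are tame, and $R$ is symmetric of rank $o(N)$. Derivatives and integrals of a polynomial are finite linear combinations of its values. Hence $\mathcal W$ contains $\nabla^2H(y)$ and $\nabla^3H(y)[v]$ for tame $y,v$, and also their integrals along segments against polynomial weights. For the same reason (3.1) gives
$$\begin{aligned}\tau(\nabla^2H(a)\nabla^2H(b))&=\zeta''(\langle a,b\rangle)+o(1),\\ \tau(\nabla^3H(a)[v]\,\nabla^2H(b))&=\zeta'''(\langle a,b\rangle)\langle v,b\rangle+o(1).\end{aligned}\tag{3.2}$$

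Let $\mathcal P_k$ be the span, with tame coefficients, of products of at most $k$ elements of $\mathcal W$. Define Wick products by $[\,]=I$, $[X]=X$ and
$$[X_1\cdots X_n]=X_1[X_2\cdots X_n]-\tau(X_1X_2)[X_3\cdots X_n].$$

**Lemma 3.3.** *Let $Y=[X_1\cdots X_n]$ with $X_i\in\mathcal W$. Then $\tau(QY)=o(1)$ for $Q\in\mathcal P_{n-1}$, and $\tau(Y^\top Y)=\prod_i\tau(X_i^2)+o(1)$.*

*Proof.* At a given point, assign to the matrices involved vectors $\mathsf x_i$ with Gram matrix $\tau(X_iX_j)$. By (3.1), traces of products agree up to $o(1)$ with the vacuum moments of the corresponding sums of creation and annihilation operators on the full Fock space. There, by induction, the Wick product maps the vacuum to $\mathsf x_1\otimes\cdots\otimes\mathsf x_n$. Both claims follow. ∎

### 3.2. The ideal

For a tame vector field $v$ let
$$\mathcal Sv=\tau(Dv)+\langle v,\nabla H(x)-\lambda(x)x\rangle,\qquad\lambda(x)=1+\langle x,\nabla H(x)\rangle .$$
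For a tame scalar $\phi$ we have $\mathcal S(\phi v)=\phi\,\mathcal Sv+O(1/N)$. Also $\mathcal Sx=0$ on the sphere. So on the sphere we may replace $v$ by its tangential part, at a cost $O(1/N)$. For tangent $v$, with $\operatorname{div}$ the divergence on the sphere,
$$N\,\mathcal Sv=\operatorname{div}v+v\cdot\nabla H+O(1).\tag{3.3}$$

For tame functions on $\Omega$ we write $F\equiv F'$ if there is a tame $v$ with
$$F-F'=\mathcal Sv+o(1)\quad\text{uniformly on }\Omega\cap S_{N-1}.$$
Congruences can be added and multiplied by tame functions, and hence substituted into polynomials. We never differentiate them.

For tame matrices we write $M\simeq M'$ if $\tau(B(M-M'))\equiv0$ for every tame $B$. This relation is preserved under multiplication by tame matrices on either side. It holds if $M-M'$ has rank $o(N)$, or is a tame matrix times a function congruent to zero. In particular, derivatives of scalar coefficients can be ignored in Jacobians.

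A probability measure $\nu$ on the sphere is *balanced* for $H$ if $\int\mathcal Sv\,d\nu=o(1)$ for every tame $v$ on the shell.

**Lemma 3.4.** *(a) Let $\nu$ be balanced and let $F\equiv0$ on $\Omega$. If $\chi$ is tame on the shell and supported in $\Omega$, then $\int\chi F^2d\nu=o(1)$.*

*(b) Suppose that on an open set $A$ the density of $\nu$ is proportional to $e^{H+G}$, where $G/N$ has Lipschitz constant $o(1)$. Suppose that $\varphi:S_{N-1}\to[0,1]$ has bounded Lipschitz constant, vanishes off $A$, and satisfies $\int\varphi\,d\nu=1-o(1)$. Then $\nu$ is balanced. In particular $c$-states are balanced for $\beta H_N^f$.*

*Proof.* (a) If $F=\mathcal Sv+o(1)$, then $\chi F^2=\mathcal S(\chi Fv)+o(1)$.

(b) For tangent $v$, (3.3) and integration by parts give
$$\int\varphi\,\mathcal Sv\,d\nu=-\frac1N\int\big(D\varphi[v]+\varphi\,DG[v]\big)d\nu+o(1)=o(1).$$
For a state take $\varphi=\min(1,d(\cdot,A^c)/c)$. ∎

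## 4. Iterative construction of magnetizations

Let $t=t(x)=\lambda(x)-\zeta'(1)$. Starting from $q_0=1$ and $m^0=x$, define
$$\lambda_{k+1}=t+\zeta'(q_k),\qquad q_{k+1}=1-\frac1{\lambda_{k+1}},\qquad b_k=(1-q_k)\zeta''(q_k),\tag{4.1}$$
$$n_k=\nabla H(m^k)-b_km^{k-1},\qquad m^{k+1}=n_k/\lambda_{k+1}.\tag{4.2}$$
Terms with index $-1$ always have coefficient zero. Put
$$z_k=\lambda_{k+1}m^k-n_k,\qquad d_k=m^k-m^{k+1}=z_k/\lambda_{k+1},\qquad\Delta_k=q_k-q_{k+1}.$$
Let $W_k=\nabla^2H(m^k)$, $c_k=\prod_{j=1}^k(1-q_j)$ and $J_k=c_k[W_{k-1}\cdots W_0]$. For $X\in\mathcal W$,
$$XJ_k=c_k[XW_{k-1}\cdots W_0]+(1-q_k)\tau(XW_{k-1})J_{k-1}.\tag{4.3}$$

**Proposition 4.1.** *Fix $k\ge0$. Suppose that $|\lambda_1|,\dots,|\lambda_k|$ are bounded away from zero on $\Omega$. Then on $\Omega$:*

*(a) $\langle m^j,m^k\rangle\equiv q_k$ for $j\le k$;*

*(b) $Dm^k\simeq J_k$;*

*(c) there is $\tilde Q_k\in\mathcal P_k$ with $\langle z_k,v\rangle\equiv\tau(\tilde Q_kDv)$ for all tame $v$;*

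*(d) $\langle z_k,m^k\rangle\equiv1-\lambda_{k+1}(1-q_k)$ and $\langle z_k,n_k\rangle\equiv0$;*

*(e) $\beta H_N(x)/N\equiv\beta H_N(m^k)/N+s\beta^2\mathrm{On}(q_k)$.*

*Proof.* At any level, (a), (b), (3.2) and (4.3) imply
$$Dn_k\simeq W_kJ_k-b_kJ_{k-1}\simeq c_k[W_k\cdots W_0].\tag{4.4}$$
So the second part of (d) follows from (a)–(c) and Lemma 3.3.

We prove the rest by induction. For $k=0$ we have $\lambda_1=\lambda$, so (c) with $\tilde Q_0=I$ is the definition of $\mathcal S$. The other claims are immediate. Assume the claims up to level $k$, and assume that $|\lambda_{k+1}|$ is bounded below. With $Q_j=\tilde Q_j/\lambda_{j+1}$,
$$\langle d_j,v\rangle\equiv\tau(Q_jDv),\qquad Q_j\in\mathcal P_j,\quad j\le k.\tag{4.5}$$

*Claims (a) and (b).* Claim (b) at level $k+1$ follows from (4.4). Lemma 3.3 then gives $\langle d_j,m^{k+1}\rangle\equiv0$ for $j\le k$. So the overlaps $\langle m^j,m^{k+1}\rangle$, $j\le k+1$, are all congruent. By (d) we have $\langle d_k,m^k\rangle\equiv\Delta_k$, so their common value is $q_{k+1}$.

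*A trace formula.* For $j\le k$ we now have $\tau(Q_kJ_j)\equiv\langle d_k,m^j\rangle\equiv\Delta_k$. By (4.3) and Lemma 3.3, for $X,X'\in\mathcal W$,
$$\tau\big(Q_k(XJ_k+X'J_{k+1})\big)\equiv\Delta_k\big\{(1-q_k)\tau(XW_{k-1})+(1-q_{k+1})\tau(X'W_k)\big\}.\tag{4.6}$$
For $\theta\in[0,1]$ let $y_\theta=m^{k+1}+\theta d_k$ and $r_\theta=q_{k+1}+\theta\Delta_k$. Then $\langle y_\theta,m^j\rangle\equiv r_\theta$ for $j\le k$, and
$$Dy_\theta\simeq\theta J_k+(1-\theta)J_{k+1},\qquad\theta(1-q_k)+(1-\theta)(1-q_{k+1})=1-r_\theta.$$

*Claim (e).* Apply (4.5) and (4.6) to $v=\int_0^1\beta\nabla H_N(y_\theta)d\theta$. This gives
$$\frac{\beta H_N(m^k)-\beta H_N(m^{k+1})}N=\langle d_k,v\rangle\equiv s\beta^2\int_{q_{k+1}}^{q_k}(1-r)\xi''(r)dr,$$
which proves (e) at level $k+1$.

*Claims (c) and (d).* Let $\bar W=\int_0^1\nabla^2H(y_\theta)d\theta$, so that $\bar Wd_k=\nabla H(m^k)-\nabla H(m^{k+1})$. By (4.2),
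$$z_{k+1}=\bar Wd_k+(\lambda_{k+2}-\lambda_{k+1})m^{k+1}+b_{k+1}m^k-b_km^{k-1}.\tag{4.7}$$
For tame $v$ we have $D(\bar Wv)\simeq\bar WDv+XJ_k+X'J_{k+1}$, where
$$X=\int_0^1\theta\,\nabla^3H(y_\theta)[v]d\theta,\qquad X'=\int_0^1(1-\theta)\nabla^3H(y_\theta)[v]d\theta.$$
Hence (4.5), (4.6) and (3.2) give
$$\langle\bar Wd_k,v\rangle=\langle d_k,\bar Wv\rangle\equiv\tau(Q_k\bar WDv)+\langle\mu m^{k-1}+\mu'm^k,v\rangle,\tag{4.8}$$
with
$$\mu=\Delta_k(1-q_k)\int_0^1\theta\zeta'''(r_\theta)d\theta,\qquad\mu'=\Delta_k(1-q_{k+1})\int_0^1(1-\theta)\zeta'''(r_\theta)d\theta.$$
Now
$$\mu+\mu'=\int_{q_{k+1}}^{q_k}(1-r)\zeta'''(r)dr=(\lambda_{k+1}+b_k)-(\lambda_{k+2}+b_{k+1}).$$
So when (4.8) is inserted in (4.7), the coefficients of $m^{k-1},m^k,m^{k+1}$ sum to zero. These terms therefore equal $\alpha d_k+\alpha'd_{k-1}$, for tame $\alpha,\alpha'$ that do not depend on $v$. This proves (c) with
$$\tilde Q_{k+1}=Q_k\bar W+\alpha Q_k+\alpha'Q_{k-1}.$$
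Finally, by (4.6) and Lemma 3.3,
$$\langle z_{k+1},m^{k+1}\rangle\equiv\Delta_k(1-q_{k+1})\tau(\bar WW_k)\equiv(1-q_{k+1})(\lambda_{k+1}-\lambda_{k+2}).$$
This is the first part of (d). ∎

We record two consequences. For $j\le k$, and for tame $v$ such that $Dv$ has rank $o(N)$,
$$\|m^j-m^k\|^2\equiv q_j-q_k,\qquad\langle v,x-m^k\rangle\equiv0.\tag{4.9}$$

The next lemma explains the role of $\Lambda$. For $q\in[0,1)$ put $t_*=\frac1{1-q}-\zeta'(q)$.

**Lemma 4.2.** *Suppose that $q\le1-\delta$ and $\Lambda(q)\le1-\delta$. There are $t_0,c,C>0$, not depending on $q$ or $s$, such that for $|t-t_*|\le t_0$ and $k\ge1$,*
$$\lambda_k\ge\tfrac12,\qquad|q_k-q|\le C(|t-t_*|+e^{-ck}),\qquad|\Delta_k|\le Ce^{-ck}.$$

*Proof.* At $t=t_*$ we have $q_k\ge q$, and for $k\ge1$
$$\frac{q_{k+1}-q}{1-q_{k+1}}=(1-q)\big(\zeta'(q_k)-\zeta'(q)\big)\le(1-\delta)\frac{q_k-q}{1-q_k}.$$
So $q_k\to q$ geometrically. The map $r\mapsto1-1/(t_*+\zeta'(r))$ has derivative $(1-q)^2\zeta''(q)\in[0,1-\delta]$ at $q$. Hence for $t$ near $t_*$ the recursion is a contraction of a small interval around $q$, which the iterates enter after boundedly many steps. ∎

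## 5. Closing the iteration at a stable solution

The TAP energy of $H$ is $H(m)+\frac N2\log(1-\|m\|^2)+N\frac{s^2\beta^2}2\mathrm{On}(\|m\|^2)$. Put $\kappa(q)=\frac1{1-q}+(1-q)\zeta''(q)$. At a point $m$ with $\|m\|^2=q$, the gradient of the TAP energy is $\nabla H(m)-\kappa(q)m$, and its Hessian is $-\mathsf M$, where
$$\mathsf M=\kappa(q)-\nabla^2H(m)+2\kappa'(q)\,m\langle m,\cdot\rangle.\tag{5.1}$$

In this section $m$ does not depend on $s$, and we assume
$$\nabla H(m)=\kappa(q)m,\qquad\mathsf M\ge\delta I,\qquad\Lambda(q)\le1-\delta.\tag{5.2}$$
The first equation keeps $q$ bounded away from $1$, so Lemma 4.2 applies. Let $\hat t=t-t_*$, and let $q_k^*$ be the value of $q_k$ at $\hat t=0$. In (4.1) we smoothly truncate $\hat t$ to $[-t_0,t_0]$, leaving it unchanged on $[-t_0/2,t_0/2]$. Then each $m^k$ is tame on the whole shell. For $K\ge2$ and $\eta\le t_0/6$ let
$$u=m^K-m,\quad u'=m^{K-1}-m,\quad\pi=\hat t^2+\|u\|^2+\|u'\|^2,\quad\Omega=\{\pi<5\eta^2\}.$$
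The untruncated $\hat t$ is used in $\pi$, so the truncation has no effect on $\Omega$.

**Proposition 5.1.** *There is $\eta_0>0$ such that for $\eta\le\eta_0$ and every fixed $K\ge2$, on $\Omega$:*

*(a) $\pi\equiv q_K^*+q_{K-1}^*-2q$;*

*(b) $\langle v,x-m\rangle\equiv0$ for every tame $v$ such that $Dv$ has rank $o(N)$;*

*(c) $\beta H_N(x)/N\equiv\beta H_N(m)/N+s\beta^2\mathrm{On}(q)$.*

*Proof.* The constants in $O(\cdot)$ will not depend on $\eta$ or $K$. Integrals in $\theta,\theta'$ are over $[0,1]$. Write $g=1-q$, $\kappa=\kappa(q)$, $\kappa'=\kappa'(q)$, and
$$\rho=\langle u,m\rangle,\quad w=\|u\|^2,\quad y_\theta=m+\theta u,\quad R_{\theta\theta'}=\langle y_\theta,y_{\theta'}\rangle=q+(\theta+\theta')\rho+\theta\theta'w.$$
Let $r=R_{11}$. By Proposition 4.1(a) and (4.9),
$$q_K\equiv r,\qquad\langle u',u\rangle\equiv w,\qquad\langle y_\theta,m^{K-1}\rangle\equiv R_{\theta1}.\tag{5.3}$$

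*Step 1: test fields.* Let $\bar W=\int\nabla^2H(y_\theta)$ and $\varsigma=\tau(\bar W^2)$. Let
$$a=\iint\theta\,\zeta'''(R_{\theta\theta'})\,y_{\theta'},\qquad a'=m^{K-1}\int\theta\,\zeta'''(\langle y_\theta,m^{K-1}\rangle).$$
Define a tame matrix $\mathsf B$ by
$$\mathsf B\psi=(g^{-1}+g\varsigma-\bar W)\psi+g\langle a,\psi\rangle u+(1-q_K)\langle a',\psi\rangle u'+2\kappa'\langle m,\psi\rangle m.$$
On $\Omega$ we have $\mathsf B=\mathsf M+O(\eta)$ for large $N$. So for small $\eta$ the inverse $\mathsf B^{-1}$ is tame and $O(1)$, and also $g^2\varsigma\le1-\delta/2$.

For $X\in\mathcal W$ put
$$L(X)=XJ_K-g\tau(X\bar W)J_K-(1-q_K)\tau(XW_{K-1})J_{K-1}.$$
Let $v$ be tame with $Dv\simeq XJ_K$, and define
$$\psi=\mathsf B^{-1}\big(v-g\tau(X\bar W)u-(1-q_K)\tau(XW_{K-1})u'\big).$$
The bracket has Jacobian $\simeq L(X)$. Let $X_\psi=\int\theta\,\nabla^3H(y_\theta)[\psi]$. By (3.2), $\tau(X_\psi\bar W)=\langle a,\psi\rangle+o(1)$ and $\tau(X_\psi W_{K-1})=\langle a',\psi\rangle+o(1)$. Hence $D(\mathsf B\psi)\simeq\mathsf BD\psi-L(X_\psi)$, and
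$$D\psi\simeq\mathsf B^{-1}L(X+X_\psi).\tag{5.4}$$

*Step 2: orthogonality.* For any $X\in\mathcal W$ let $Y_n=c_K[\bar W\cdots\bar WXW_{K-1}\cdots W_0]$, with $n$ factors $\bar W$. Then $\bar WY_0=Y_1+\tau(X\bar W)J_K$, and $\bar WY_n=Y_{n+1}+\varsigma Y_{n-1}$ for $n\ge1$. Telescoping and using (4.3),
$$(g^{-1}+g\varsigma-\bar W)\sum_{n=0}^Mg^{n+1}Y_n=L(X)-g^{M+1}Y_{M+1}+\varsigma g^{M+2}Y_M.$$
The first factor differs from $\mathsf B$ by a matrix of rank at most three. Each $Y_n$ is a Wick product of length greater than $K$. So for $Q\in\mathcal P_K$, Lemma 3.3 and the Cauchy–Schwarz inequality give
$$|\tau(Q\mathsf B^{-1}L(X))|\le C(g^2\varsigma)^{M/2}+o(1),$$
with $C$ independent of $M$. As $M$ is arbitrary, the left side is $o(1)$. By (4.5) and (5.4),
$$\langle d_j,\psi\rangle\equiv0\qquad\text{for }j\le K.\tag{5.5}$$

*Step 3: a scalar identity.* Pair the equation defining $\psi$ with $u$. We have
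$$\bar Wu=\nabla H(m^K)-\nabla H(m)=\lambda_{K+1}m^{K+1}+b_Km^{K-1}-\kappa m.$$
By (5.5) we may replace $m^{K\pm1}$ by $m+u$ in inner products with $\psi$. Using (5.3), we obtain
$$\langle v,u\rangle-w\big\{g\tau(X\bar W)+(1-r)\tau(XW_{K-1})\big\}\equiv\alpha\langle\psi,u\rangle+\alpha'\langle\psi,m\rangle.\tag{5.6}$$
Here, with $\tilde\kappa=t+\zeta'(r)+(1-r)\zeta''(r)$,
$$\alpha=g^{-1}-\tilde\kappa+g\iint\big\{\zeta''(R_{\theta\theta'})+\theta\theta'w\,\zeta'''(R_{\theta\theta'})\big\}+(1-r)w\int\theta\,\zeta'''(R_{\theta1}),$$
$$\alpha'=\kappa-\tilde\kappa+2\kappa'\rho+gw\iint\theta\,\zeta'''(R_{\theta\theta'})+(1-r)w\int\theta\,\zeta'''(R_{\theta1}).$$

These are polynomials in $(w,\rho,\hat t)$. We claim that they vanish at $\rho=\hat t=0$ for every $w$. At such a point let $\bar D=\int\zeta''(q+\theta w)$. Then $1-r=g-w$ and $\tilde\kappa=g^{-1}+w\bar D+(1-r)\zeta''(r)$. The double integral in $\alpha$ equals $\bar D$, and
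$$w\iint\theta\,\zeta'''(R_{\theta\theta'})=\bar D-\zeta''(q),\qquad w\int\theta\,\zeta'''(R_{\theta1})=\zeta''(r)-\bar D.$$
Thus $\alpha=\alpha'=\bar D\,(g-w-(1-r))=0$.

Write $\mathcal O$ for any expression $\phi_1\hat t+\phi_2\rho$ with tame $\phi_1,\phi_2=O(\eta)$. Let $\ell=g^{-2}-\zeta''(q)$, so that $\kappa'=\ell+g\zeta'''(q)$. Linearizing at the origin gives
$$\alpha\langle\psi,u\rangle=\mathcal O\quad\text{if }\psi=O(1),\qquad\alpha'=-(\hat t-2\ell\rho)+\mathcal O.$$

*Step 4: $\hat t\equiv\rho\equiv0$.* Take $v=m$ and $X=0$ in (5.6). This gives
$$\rho+\phi\,(\hat t-2\ell\rho)\equiv\mathcal O\tag{5.7}$$
with a tame $\phi=O(1)$.

Next take $v=\nabla H(m^K)-\kappa m$ and $X=W_K$. Now $\psi=O(\eta)$, so the right side of (5.6) is $\mathcal O$. Write $\nabla H(m^K)=\lambda_{K+1}m^K+b_Km^{K-1}-z_K$. By Proposition 4.1(c),(d), the left side of (5.6) is congruent to
$$\tilde\kappa(\rho+w)-\kappa\rho-1+(t+\zeta'(r))(1-r)-w\Big\{g\int\zeta''(R_{\theta1})+(1-r)\zeta''(r)\Big\}.$$
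At $\rho=\hat t=0$ this polynomial equals $g(g^{-1}+w\bar D)-1-gw\bar D=0$. Its linear part at the origin is $g(\hat t-2\ell\rho)$. Therefore
$$\hat t-2\ell\rho\equiv\mathcal O.\tag{5.8}$$

Equations (5.7) and (5.8) form a linear system for $(\rho,\hat t-2\ell\rho)$ with tame coefficients. Its matrix is unipotent up to $O(\eta)$, so it has a tame inverse for small $\eta$. Hence $\hat t\equiv\rho\equiv0$, and the right side of (5.6) is always congruent to zero.

*Step 5: conclusion.* The difference $q_k-q_k^*$ is a tame multiple of $\hat t$. So $\|m^k-m\|^2\equiv q_k^*-q$ for $k=K-1,K$, which is (a). Claim (b) follows from (4.9) and from (5.6) with $X=0$.

For (c) take $v=\int\beta\nabla H_N(y_\theta)$ and $X=\int\theta\beta\nabla^2H_N(y_\theta)$. Since $\iint\theta\xi''(q+\theta\theta'w)=\int(1-\theta)\xi''(q+\theta w)$, equation (5.6) gives
$$\frac{\beta H_N(m^K)-\beta H_N(m)}N\equiv s\beta^2w\int(g-\theta w)\xi''(q+\theta w)\equiv s\beta^2\big(\mathrm{On}(q)-\mathrm{On}(q_K)\big).$$
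Adding Proposition 4.1(e) completes the proof. ∎

## 6. Construction of the states

Let $m$ be a $\delta$-stable solution, with $q=\|m\|^2$ and $g=1-q$.

### 6.1. Switching on the disorder

Let $H_0(x)=-N\log(1-\langle x,m\rangle)$, smoothly cut off for $|\langle x,m\rangle|>(1+\sqrt q)/2$. Let $P$ project onto the span of $m$ and of the eigenvectors of $\beta\nabla^2H_N^f(m)$ with eigenvalue above $2\beta\sqrt{\xi''(q)}+\delta^2/8$. By Lemma 3.1 it has rank $o(N)$. Define
$$H_s=s\beta H_N^f+(1-s)H_0-s(1-s)N\Big\{g\beta^2\xi''(q)\langle m,x-m\rangle+\frac\Gamma2\|P(x-m)\|^2\Big\}.$$
This is $s\beta H_N$ plus a field. We attach a subscript $s$ to the associated objects of Sections 3–5.

We check (5.2). By construction $\nabla H_s(m)=\kappa_s(q)m$. With $\gamma=g\beta\sqrt{\xi''(q)}\le1-\delta/2$, the quadratic form $\mathsf M_s$ on $\ker P$ is at least
$$(1-s\gamma)^2/g-\delta^2/8\ge\delta^2/8.$$
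Also $\mathsf M_0\ge I$ and $\mathsf M_1\ge\delta I$, and $\mathsf M_s$ increases with $\Gamma$. So $\mathsf M_s$ is uniformly positive for $s$ near $0$ or $1$, for every $\Gamma\ge0$. For the remaining $s$ it is uniformly positive once $\Gamma$ is a large constant. Thus (5.2) holds for all $s$, with a smaller $\delta$.

Since the third derivative of $H_{\rm TAP}/N$ is bounded near them, distinct $\delta$-stable solutions are at least a constant distance apart. Fix $\eta\le\eta_0$ smaller than a quarter of this distance. By Lemma 4.2, fix $K$ so that $q_K^*+q_{K-1}^*-2q\le\eta^2/2$ for all $s$. These choices do not depend on $m$. At $s=1$ the untruncated iteration does not depend on $m$ either. Hence
$$\text{the sets }\{\pi_1<4\eta^2\}\text{ belonging to different solutions are disjoint.}\tag{6.1}$$

### 6.2. The flow

Let $\mathcal F_s$ be the TAP energy of $H_s$ at $m$. Then $\mathcal F_0=-\frac N2\log g$ and $\mathcal F_1=H_{\rm TAP}(m)$. For any field $h$, Proposition 5.1(b) with $v=\int_0^1\nabla h(m+\theta(x-m))d\theta$ gives $h(x)/N\equiv h(m)/N$. Since $\partial_sH_s$ is $\beta H_N$ plus a field, Proposition 5.1(c) gives $\partial_sH_s/N\equiv\partial_s\mathcal F_s/N$. So there is a tame tangent vector field $v_s$ with
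$$\partial_s(H_s-\mathcal F_s)/N=\mathcal S_sv_s+o(1)\qquad\text{on }\{\pi_s<5\eta^2\}\cap S_{N-1}.\tag{6.2}$$

We start from the Möbius transformation of the sphere
$$T_0(y)=\frac1{1+\langle m,y\rangle}\Big(m+\sqrt g\,y+\frac{\langle m,y\rangle}{1+\sqrt g}\,m\Big).$$
Its inverse is obtained by replacing $m$ with $-m$, and its conformal factor is $(1-\langle m,T_0y\rangle)/\sqrt g$.

Let $\chi$ be a smooth cutoff that equals $1$ on $[0,4\eta^2]$ and is supported in $(-\infty,5\eta^2)$. Define $T_s$ by
$$\partial_sT_s=-\big(\chi(\pi_s)v_s\big)\circ T_s.$$
The maps $T_s$ and $T_s^{-1}$ are tame diffeomorphisms of the sphere. Put
$$N\Phi_s=H_s\circ T_s+\log\operatorname{Jac}T_s-\mathcal F_s,\qquad\Pi=\eta^{-2}\sup_s\pi_s\circ T_s.$$
Thus $T_s$ maps $e^{N\Phi_s}dE$ to $e^{H_s-\mathcal F_s}dE$. The function $\Pi$ has bounded Lipschitz constant. The formula for the conformal factor shows that $N\Phi_0$ is tame. By Liouville's formula, (3.3) and (6.2),
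$$\partial_s\Phi_s=\mathsf r_s\circ T_s,\quad\text{where }\mathsf r_s\text{ is tame and is }o(1)\text{ on }\{\pi_s<4\eta^2\}.\tag{6.3}$$

The next lemma shows that balanced measures stay in the region where $\mathsf r_s$ is small.

**Lemma 6.1.** *Let $s_0\in\{0,1\}$ and let $\varrho$ be a probability measure on the sphere. Suppose that $(T_{s_0})_\#\varrho$ is balanced for $H_{s_0}$, and that $\varrho(\pi_{s_0}\circ T_{s_0}\le\eta^2)=1-o(1)$. Then $\varrho(\Pi\le2)=1-o(1)$.*

*Proof.* Choose a fixed finite grid in $[0,1]$ such that $\pi_s\circ T_s$ varies by at most $\eta^2$ between neighboring points. It suffices to pass both hypotheses from a grid point $s$ to a neighbor $s'$.

Suppose that $\pi_s(T_sy)\le\eta^2$. Then $\pi\le2\eta^2$ along the trajectory of $y$ between $s$ and $s'$. By (6.3), $\Phi_{s'}-\Phi_s=o(1)$ on a cap of fixed radius around $y$. By Lemma 3.2 its derivative at $y$ is $o(1)$.

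Let $v$ be a tame tangent field. Let $v'$ be its pullback by $T_{s'}$, and let $v''$ be the pushforward of $v'$ by $T_s$. Divergence with respect to a measure is invariant under diffeomorphisms, so (3.3) gives
$$(\mathcal S_{s'}v)\circ T_{s'}=\tfrac1N\operatorname{div}v'+D\Phi_{s'}[v']+o(1).\tag{6.4}$$
The same formula holds with $s$ and $v''$ in place of $s'$ and $v$. Subtracting,
$$(\mathcal S_{s'}v)\circ T_{s'}=(\mathcal S_sv'')\circ T_s+D(\Phi_{s'}-\Phi_s)[v']+o(1).$$
Hence $(T_{s'})_\#\varrho$ is balanced for $H_{s'}$. It gives mass $1-o(1)$ to $\{\pi_{s'}\le2\eta^2\}$. By Proposition 5.1(a), Lemma 3.4(a) and the choice of $K$, it gives mass $1-o(1)$ to $\{\pi_{s'}\le\eta^2\}$. ∎

*Proof of Theorem 1.3.* Formula (6.4) at $s'=0$ shows that $(T_0)_\#E$ is balanced for $H_0$. Under this measure $\langle x,m\rangle=q+o(1)$ in probability. Then $\nabla H_0(x)=m/g+o(1)$ and $\hat t=o(1)$, and inductively $m^k=m+o(1)$ for $k\ge1$. So Lemma 6.1 applies to $\varrho=E$. Concentration of measure on the sphere improves its conclusion to
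$$E[\Pi\ge5/2]\le e^{-cN}.\tag{6.5}$$

Let $\tilde\chi$ be a smooth cutoff that equals $1$ on $[0,3\eta^2]$ and is supported in $(-\infty,4\eta^2)$. Set
$$\tilde\Phi=\Phi_0+\int_0^1\big(\tilde\chi(\pi_s)\mathsf r_s\big)\circ T_s\,ds,\qquad\nu_m\propto(T_1)_\#\big(e^{N\tilde\Phi}dE\big),\qquad A_m=T_1\{\Pi<3\}.$$
The function $\tilde\Phi$ is tame, is $o(1)$ on the whole sphere, and equals $\Phi_1$ on $\{\Pi<3\}$. This gives (S1). Together with (6.5) it gives
$$Z_N(A_m)=e^{H_{\rm TAP}(m)}E\big[1_{\{\Pi<3\}}e^{N\tilde\Phi}\big]=e^{H_{\rm TAP}(m)+o(N)}.$$
Property (S2) follows from (6.5), since $\Pi\circ T_1^{-1}$ is Lipschitz.

By Lemma 3.2, the Riemannian Hessian of $N\tilde\Phi$ is $o(1)$ in the Euclidean metric. The Ricci curvature of $S_{N-1}$ is $(N-2)/N$. By the Bakry–Émery criterion [BGL14], the normalized measure $e^{N\tilde\Phi}dE$ satisfies (S3) with $c=1/4$. Since $T_1$ has bounded differential, $\nu_m$ satisfies (S3).

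The sets $A_m$ are disjoint by (6.1). Finally, $\nu_m$ is balanced by Lemma 3.4(b). Proposition 5.1(b) with the constant vector $v=\int\sigma\,d\nu_m-m$, and Lemma 3.4(a), give $\|v\|=o(1)$. ∎

**Remark 6.2.** Run the diffusion on the sphere with generator $\Delta+\beta\nabla H_N^f\cdot\nabla$, starting from any law bounded by $e^{cN/2}\nu_m$. Its law at time $T$ is within
$$C\sqrt N\big(e^{-2cT}+\sqrt T\,e^{-cN/4}\big)$$
of $\nu_m$ in total variation. Indeed, for the Langevin diffusion of $\nu_m$ the first term follows from (S3). The two drifts agree on $A_m$ and differ by at most $C\sqrt N$ elsewhere. Girsanov's theorem, (S2) and Pinsker's inequality then give the second term.

## 7. Proof that every state comes from a TAP solution

Let $H=\beta H_N^f$ and $\zeta=\beta^2\xi$. Let $(\nu,A)$ be a $c$-state, with barycenter $\bar m$. In this section $c$ is fixed, and other constants may depend on it. Property (S3) implies a Poincaré inequality with bounded constant. For $F$ that is $1$-Lipschitz with respect to $\|\cdot\|$, it also implies [BGL14]
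$$\int e^{aN(F-\int Fd\nu)}d\nu\le e^{a^2N/(4c)}\qquad\text{for }a\in\mathbb R.\tag{7.1}$$

It suffices to treat sequences of states along which $\int t\,d\nu\to\bar t$ and $\|\bar m\|^2\to q$, provided that the constants we obtain do not depend on the sequence. By (7.1), $t(x)\to\bar t$ in probability. By Lemma 3.4, any congruence valid for $t$ near $\bar t$ holds up to an error that tends to zero in probability.

**Lemma 7.1.** *We have $\bar t=\frac1{1-q}-\zeta'(q)$ and $\|\nabla H_{\rm TAP}(\bar m)\|=o(1)$. Moreover $q\le1-\delta_1$ and $\Lambda(q)\le1-\delta_1$ for some $\delta_1=\delta_1(c)>0$.*

*Proof.* Evaluate the recursion (4.1) at $\bar t$. We first show that no $\lambda_k$ vanishes. If $\lambda_{k+1}$ were the first to do so, then $z_k=-n_k+o(1)$ in probability. Proposition 4.1(d) would give both $\|z_k\|\to0$ and $\langle z_k,m^k\rangle\to1$, which is impossible. So Proposition 4.1 applies at every level, for $t$ close enough to $\bar t$. We extend $m^k$ to a tame map on the shell by a cutoff in $t$.

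By (4.9), the mean of $m^k$ is $\bar m+o(1)$. Hence
$$\int\|m^k-\bar m\|^2d\nu\to q_k-q,\qquad\int\|d_k\|^2d\nu\to\Delta_k.\tag{7.2}$$
In particular $q\le q_{k+1}\le q_k$. Apply the Poincaré inequality to each coordinate of $m^k$. By Proposition 4.1(b) and Lemma 3.3,
$$q_k-q\le C\prod_{j=0}^{k-1}(1-q_{j+1})^2\zeta''(q_j)\le C\prod_{j=1}^{k-1}(1-q_j)^2\zeta''(q_j).$$
On the other hand,
$$\Delta_j=(1-q_j)(1-q_{j+1})\big(\zeta'(q_{j-1})-\zeta'(q_j)\big)\ge(1-q_j)^2\zeta''(q_j)\,\Delta_{j-1},$$
and $1/\Delta_0=\lambda_1\le C$. Therefore
$$0\le q_k-q\le C(q_{k-1}-q_k)\qquad\text{for all }k\ge1.\tag{7.3}$$

So $q_k\downarrow q$ geometrically, and $q$ is a fixed point of $\phi(r)=1-1/(\bar t+\zeta'(r))$. This is the formula for $\bar t$. The map $\phi$ is strictly increasing on $[q,1]$, and its iterates from $1$ converge to $q$. Hence $\phi(r)<r$ on $(q,1]$. By (7.3), $\phi'(q)<1$. These two facts say that $\Lambda(q)<1$. The bounded pairs $(\bar t,q)$ with $q\ge0$ that satisfy (7.3) form a compact set, which gives a uniform $\delta_1$.

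Finally, insert (7.2) in (4.2), and let first $N\to\infty$ and then $k\to\infty$. This gives $\|\nabla H(\bar m)-\kappa(q)\bar m\|\to0$. ∎

**Lemma 7.2.** *For large $N$, the matrix $\mathsf M=-\nabla^2H_{\rm TAP}(\bar m)$ satisfies $\mathsf M\ge\delta_2I$, where $\delta_2=\delta_2(c)>0$.*

*Proof.* By Lemma 3.1, the limiting spectral distribution of $\mathsf M$ is supported above $\kappa(q)-2\sqrt{\zeta''(q)}\ge\delta_1^2/4$. So the spectral projection $P$ of $\mathsf M$ on $(-\infty,\delta_1^2/8]$ has rank $o(N)$. We may assume $P\ne0$. Let $\omega$ be a $\|\cdot\|$-unit eigenvector for the lowest eigenvalue $\mu_0$.

For a small fixed $\varepsilon>0$ let $d\nu^\varepsilon\propto e^{\varepsilon\omega\cdot x}d\nu$. By (7.1) and the Cauchy–Schwarz inequality, $\nu^\varepsilon(B)\le\nu(B)^{1/2}e^{C\varepsilon^2N}$ for every set $B$. By (S2) and Lemma 3.4(b), $\nu^\varepsilon$ is balanced for $H+\varepsilon\omega\cdot x$. From now on $t$ and $m^k$ refer to this Hamiltonian.

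The Poincaré inequality gives $\int\|P(x-\bar m)\|^2d\nu=o(1)$. So with $\nu^\varepsilon$-probability $1-o(1)$,
$$|t-\bar t|+|\langle x,\bar m\rangle-q|+\|P(x-\bar m)\|\le C\varepsilon,\qquad\langle\omega,x-\bar m\rangle\ge-\varepsilon^2.$$
The first bound comes from (7.1), and the second from Jensen's inequality for the normalizing constant.

Lemma 4.2 applies to these values of $t$. Fix a large $k$ and put $b=m^k-\bar m$. By Proposition 4.1 and (4.9),
$$\|b\|^2\equiv q_k-2\langle x,\bar m\rangle+q,\qquad\|P(m^k-x)\|^2\equiv0,\qquad\|d_j\|^2\equiv\Delta_j.$$
Combining these with (4.2) and Lemma 3.4(a), we find a point $x$ at which
$$\|\nabla H_{\rm TAP}(\bar m+b)+\varepsilon\omega\|\le\varepsilon^2,\quad\|b\|\le C\sqrt\varepsilon,\quad\|Pb\|\le C\varepsilon,\quad\langle\omega,b\rangle\ge-2\varepsilon^2.$$

Taylor's formula gives $\|\mathsf Mb-\varepsilon\omega\|\le C\|b\|^2+2\varepsilon^2$. Projecting on $\ker P$ gives $\|b-Pb\|\le C\|b\|^2+C\varepsilon^2$, and therefore $\|b\|\le C\varepsilon$. Pairing with $\omega$ now gives
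$$\mu_0\langle\omega,b\rangle\ge\varepsilon-C\varepsilon^2.$$
Since $\mu_0$ is bounded and $-2\varepsilon^2\le\langle\omega,b\rangle\le C\varepsilon$, for small $\varepsilon$ this forces $\mu_0\ge1/(2C)$. ∎

*Proof of Theorem 1.4.* Maximize $H_{\rm TAP}$ over a small ball around $\bar m$. By Lemmas 7.1 and 7.2, the maximizer is a $\delta$-stable solution $m$ with $\|m-\bar m\|=o(1)$, where $\delta=\delta(c)$.

Consider the construction of Section 6 for $m$. By Lemma 7.1, (7.1) and (7.2), we have $\nu(\pi_1\le\eta^2)=1-o(1)$. So Lemma 6.1 applies with $s_0=1$ and $\varrho=(T_1^{-1})_\#\nu$. Together with (7.1) it gives
$$\nu\big(\Pi\circ T_1^{-1}\ge5/2\big)\le e^{-c'N}.$$
With (S2), this yields a function $\varphi:S_{N-1}\to[0,1]$ with bounded Lipschitz constant that vanishes off $A\cap A_m$ and satisfies $\nu(\varphi\ne1)\le e^{-c'N}$.

On $A\cap A_m$ the measures $\nu$ and $\nu_m$ are proportional. Hence $\int|\nabla\varphi|^2d\nu_m\le e^{-c'N}\int\varphi^2d\nu_m$. The Poincaré inequality for $\nu_m$ then gives
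$$\nu_m(A\cap A_m)\ge\frac{(\int\varphi\,d\nu_m)^2}{\int\varphi^2d\nu_m}\ge1-Ce^{-c'N}.$$
So both measures are exponentially close to $\mathcal G(\cdot\,|A\cap A_m)$. Uniqueness of $m$ follows because the sets $A_m$ are disjoint. ∎

## 8. The Gibbs measure of the pure model

Let $H=\beta H_N$ and $\zeta(x)=\beta^2x^p$, with $p\ge3$ and $\beta>\beta_d$. For $q\in(0,1)$ define
$$\gamma=(1-q)\sqrt{\zeta''(q)},\qquad\mathsf e=q\kappa(q)/p,\qquad\mathsf f=\mathsf e+\tfrac12\log(1-q)+\tfrac{\beta^2}2\mathrm{On}(q),$$
$$\Sigma=\frac12+\frac12\log\frac q{\zeta'(q)}-\log(1-q)+\frac{\gamma^2}2-\frac{\mathsf e^2}{2\zeta(q)}.$$
Note that $\kappa(q)=\sqrt{\zeta''(q)}\,(\gamma+1/\gamma)$.

We use the known value of the limiting free energy $F(\beta)$ [Sub21b]. Up to a critical value $\beta_c$ it equals $\beta^2/2$. For $\beta>\beta_c$ it equals $\mathsf f$, evaluated at the larger of the two $q$ with
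$$\gamma<1,\qquad\gamma+1/\gamma=2E_0/E_\infty.$$
Here $E_\infty=2\sqrt{(p-1)/p}$, and $E_0>E_\infty$ is the limit of $\max_{S_{N-1}}H_N/N$. At this $q$ we have $\mathsf e=\beta q^{p/2}E_0$, and
$$\Sigma=\tfrac12+\tfrac12\log(p-1)-\log\gamma+\tfrac12\gamma^2-\tfrac12E_0^2.$$
This is the complexity at $E_0$, which is zero [ABČ13].

For $\beta>\beta_c$ we fix this $q$. For $\beta_d<\beta\le\beta_c$ we let $q$ be the largest root of $\zeta'(q)=q/(1-q)$. In both cases $F$ is differentiable at $\beta$, and
$$\gamma<1,\qquad q>\frac{p-2}p,\qquad\Sigma+\mathsf f=F(\beta),\qquad1+p\beta F'(\beta)-p\beta^2=t_*.\tag{8.1}$$
For $\beta>\beta_c$, the last identity follows from $\beta F'=\mathsf e+\beta^2\mathrm{On}(q)$. For $\beta\le\beta_c$, convexity and the annealed bound give $F'=\beta$. In that case $q>\frac{p-2}{p-1}$ and $\gamma^2=(p-1)(1-q)$, and substitution gives
$$t_*=1,\qquad\mathsf e=\zeta(q)+q,\qquad2\Sigma=-\log(1-q)-q-\zeta(q).$$

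The function $\gamma$ is decreasing to the right of $(p-2)/p$. It follows that $\Lambda(q)=\gamma^2<1$. By homogeneity, $\nabla^2H(m)m=(p-1)\nabla H(m)$. So for $\|m\|^2=q$, (5.1) gives
$$\mathsf Mm=\mu_*m-(p-1)\nabla H_{\rm TAP}(m),\qquad\mu_*=2q\sqrt{\zeta''(q)}\,(1-\gamma^{-2})\gamma'(q)>0.\tag{8.2}$$

Thus stability can fail only through an outlying eigenvalue of the compression $X_m$ of $\nabla^2H(m)$ to $m^\perp$. Let $3a=\kappa(q)-2\sqrt{\zeta''(q)}>0$. Let $D_\varepsilon$ be the set of $x\in S_{N-1}$ for which some $m$ with $\|m\|^2=q$ satisfies
$$|\langle x-m,m\rangle|\le\varepsilon^2,\qquad\|\nabla H_{\rm TAP}(m)\|\le\varepsilon^2,\qquad\lambda_{\max}(X_m)\ge2\sqrt{\zeta''(q)}+2a.$$

**Lemma 8.1.** *For small $\varepsilon$ and large $N$, we have $\mathbb E[1_{\mathcal R_N}Z_N(D_\varepsilon)]\le e^{N(F(\beta)-c)}$.*

*Proof.* Work on $\mathcal R_N$, and let $x\in D_\varepsilon$ with witness $m$. Define the matrix $\mathsf N=\max(|\kappa(q)-X_m|,a)$ by functional calculus. By the semicircle law,
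$$\frac1N\log\det\mathsf N=-\log(1-q)+\frac{\gamma^2}2+o(1).$$
Lift the ellipsoid $\{v\perp m:\|\mathsf Nv\|\le\varepsilon\}$ to the sphere of radius $\sqrt q$, by $m'=v+\sqrt{1-\|v\|^2/q}\,m$. The image has normalized surface measure at least
$$V=\exp\Big(N\Big\{\log\frac\varepsilon{\sqrt q}+\log(1-q)-\frac{\gamma^2}2+o(1)\Big\}\Big).$$
By Taylor's formula and homogeneity, every such $m'$ satisfies $|\langle x-m',m'\rangle|\le C\varepsilon$ and
$$\|\nabla H_{\rm TAP}(m')\|\le\varepsilon+C\varepsilon^2,\qquad\lambda_{\max}(X_{m'})\ge2\sqrt{\zeta''(q)}+a.$$
Call these two events $G_{m'}$ and $O_{m'}$. On $G_{m'}$ we have $H(m')/N=\mathsf e+O(\varepsilon)$.

Consider the recentered Hamiltonian
$$H^{m'}(\hat\sigma)=H(m'+\hat\sigma)-H(m')-\nabla H(m')\cdot\hat\sigma,\qquad\hat\sigma\perp m'.$$
Integrate over $m'$, and use the Lipschitz bound on $H$ to project the band around $m'$ onto its central slice. By rotation invariance, for any fixed $m'$ and any $\hat\sigma\perp m'$ with $\|\hat\sigma\|^2=1-q$,
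$$\mathbb E[1_{\mathcal R_N}Z_N(D_\varepsilon)]\le V^{-1}e^{N(\mathsf e+\frac12\log(1-q)+C\varepsilon)}\,\mathbb E\big[1_{G_{m'}}1_{O_{m'}}e^{H^{m'}(\hat\sigma)}\big].$$

By [Bel22, Lemma 3.2], the process $H^{m'}$ is independent of $\nabla H(m')$, and $H^{m'}(\hat\sigma)$ has variance $N\beta^2\mathrm{On}(q)$. This process determines $X_{m'}$. The tangential gradient has independent entries of variance $\zeta'(q)$ and is independent of $H(m')$. Hence
$$\mathbb P(G_{m'})\le\exp\Big(N\Big\{\log\varepsilon+\frac12-\frac12\log\zeta'(q)-\frac{\mathsf e^2}{2\zeta(q)}+C\varepsilon\Big\}\Big).$$

Under the tilt by $e^{H^{m'}(\hat\sigma)}$, the matrix $X_{m'}/\sqrt{\zeta''(q)}$ is a GOE matrix plus a rank one matrix of norm $\gamma<1$. Its largest eigenvalue therefore tends to $2$ [CDF09]. By Gaussian concentration, $O_{m'}$ has tilted probability at most $e^{-cN}$, with $c$ independent of $\varepsilon$. Altogether the exponent is at most $\Sigma+\mathsf f-c+C\varepsilon$, and (8.1) completes the proof. ∎

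*Proof of Theorem 1.5.* Fix $\varepsilon$ as in Lemma 8.1, and let $\delta=\frac12\min(a,\mu_*,1-\gamma^2)$. Let $\eta$ and $K$ be as in Section 6. Then take $\varepsilon'>0$ sufficiently small.

Here $t(x)=1+pH(x)/N-p\beta^2$. Since $F$ is differentiable and the free energy has Gaussian concentration, $H_N/N$ concentrates exponentially at $F'(\beta)$ under $\mathcal G$. By (8.1) and Lemma 8.1, on an event $\mathcal R_N'\subset\mathcal R_N$ of probability at least $1-e^{-cN}$,
$$\mathcal G\big(D_\varepsilon\cup\{|t-t_*|>\varepsilon'\}\big)\le e^{-cN}.\tag{8.3}$$

Let $B=S_{N-1}\setminus\bigcup_mA_m$. By (S1) and (S2), it suffices to show that $\mathcal G(B)$ is exponentially small on $\mathcal R_N'$. Suppose not. Then along a sequence of realizations $\mathcal G(B)\ge e^{-\vartheta_N^2N}$, where $\vartheta_N\to0$ and $N\vartheta_N^2\to\infty$. Let
$$d\nu\propto e^{-N\vartheta_Nd(x,B)}d\mathcal G.$$
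This measure is balanced by Lemma 3.4(b). It is bounded by $e^{o(N)}\mathcal G$, and $\nu(d(x,B)>2\vartheta_N)\to0$.

Fix a large $k$. By (8.3), Proposition 4.1 and Lemma 4.2, with $\nu$-probability $1-o(1)$ we have $x\notin D_\varepsilon$ and
$$\big|\|m^k\|^2-q\big|+|\langle x-m^k,m^k\rangle|+\|\nabla H_{\rm TAP}(m^k)\|\le C\varepsilon'.$$
Rescale $m^k$ to norm $\sqrt q$. Since $x\notin D_\varepsilon$, the form $\mathsf M$ at this point is at least $a$ on its orthogonal complement. With (8.2), this shows that there is a $\delta$-stable solution $m$ within $C\varepsilon'$ of $m^k$. By (4.9) and the choice of $K$, with probability $1-o(1)$ the function $\pi_1$ of this solution satisfies $\pi_1(x)\le\frac34\eta^2$.

The sets $B_m=\{\pi_1<\eta^2\}$ are disjoint by (6.1). So for a family of solutions whose sets $B_m$ have total $\nu$-mass $1-o(1)$,
$$\nu\big(\pi_1\le\tfrac34\eta^2\,\big|\,B_m\big)=1-o(1).$$
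For these solutions $\nu(\cdot\,|B_m)$ is balanced, by Lemma 3.4(b). By Lemma 6.1 it gives mass $1-o(1)$ to $T_1\{\Pi\le2\}$. That set is at distance at least $c$ from $B$. This contradicts $\nu(d(x,B)>2\vartheta_N)\to0$. ∎

## Appendix

*Proof of Lemma 3.1.* For large $L$, the event $\mathcal L_N=\{\sup_{B_N}|H_N|\le LN\}$ has probability at least $1-e^{-2N}$ [Bel22, Appendix]. On this event $\nabla^2H_N$ is bounded and Lipschitz on every ball.

Fix $n$, $R$ and points $a_1,\dots,a_n$ of norm at most $R$. Let $X_i$ be the compression of $\nabla^2H_N(a_i)$ to the orthogonal complement of their span. On $\mathcal L_N$, compressing changes the left side of (3.1) by $O(1/N)$. Differentiating the covariance of $H_N$ gives
$$\mathbb E[(X_i)_{kl}(X_j)_{k'l'}]=\tfrac1N\xi''(\langle a_i,a_j\rangle)(\delta_{kk'}\delta_{ll'}+\delta_{kl'}\delta_{lk'}).$$
So the $X_i$ are distributed as linear combinations, with bounded coefficients, of $n$ independent GOE matrices. By asymptotic freeness [AGZ10, Theorem 5.4.2], the difference between $\tau(X_1\cdots X_n)$ and the sum in (3.1) tends to zero in probability, uniformly in the $a_i$.

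Let $\varphi(x)=\max(-C,\min(x,C))$, with $C$ so large that $\varphi(X_i)=X_i$ on $\mathcal L_N$. The map $X\mapsto\varphi(X)$ is $1$-Lipschitz in the Hilbert–Schmidt norm. Therefore $\tau(\varphi(X_1)\cdots\varphi(X_n))$ is an $O(1/N)$-Lipschitz function of independent standard Gaussians. So for fixed $\varepsilon$, the probability that $\mathcal L_N$ holds and the error in (3.1) exceeds $\varepsilon$ is at most $e^{-cN^2}$.

A union bound over a net of size $e^{CN}$ makes this estimate simultaneous in the $a_i$. Letting $n$, $R$ and $1/\varepsilon$ grow sufficiently slowly with $N$ defines $\mathcal R_N$. ∎
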